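# Ax–Lindemann and Ax–Schanuel theorems for definable sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao's Ax–Lindemann theorem describes the algebraic subsets of the preimage of a subvariety of a mixed Shimura variety. We describe all subsets of this preimage that are definable in an o-minimal structure. For a class including $\mathcal A_g$ and the universal abelian variety, we prove the Ax–Schanuel theorem with the algebraic subvariety replaced by any closed analytic set definable in $\mathbb R_{\mathrm{an,exp}}$. We also prove the Bloch–Ochiai theorem for all mixed Shimura varieties. These results rest on an Ax–Schanuel inequality with coefficients in an arbitrary differential field.

## 1. Introduction

Let $S$ be a connected mixed Shimura variety, with connected datum $(P,X)$ and uniformization $\mathrm{unif}:X\to S$. The space $X$ is a semialgebraic open subset of a homogeneous variety $X^\vee$. We always take $P$ to be the generic Mumford–Tate group, and write $P_0$ for its reductive quotient. "Definable" allows parameters.

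### Known results

Gao [G1, Theorem 1.2] proved that, for a closed subvariety $Y\subset S$, every maximal irreducible algebraic subset of $\mathrm{unif}^{-1}(Y)$ is weakly special. This has been extended in two directions.

*Ax–Schanuel theorems.* These are due to Mok–Pila–Tsimerman [MPT] for pure Shimura varieties, Gao [G2] for universal abelian varieties, Bakker–Tsimerman [BT1] for variations of Hodge structure, and Gao–Klingler [GK] and Chiu [C1] for mixed variations. The strongest forms, for flat principal bundles and period torsors, are due to Blázquez-Sanz–Casale–Freitag–Nagloo [BCFN], Chiu [C2] and Bakker–Tsimerman [BT2]. They all concern intersections with algebraic varieties.

*Non-algebraic sets.* Ullmo–Yafaev [UY1] and Peterzil–Starchenko [PS2] studied unbounded definable sets in the universal cover of an abelian variety. For Shimura varieties, the case of entire curves was treated by Ullmo–Yafaev [UY2] and Giacomini [Gi1, Gi2].

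### New results

**Theorem A (definable Ax–Lindemann).** *Let $Y\subset S$ be a closed subvariety. Let $Z\subset\mathrm{unif}^{-1}(Y)$ be any set definable in an o-minimal expansion of the real field. Then $Z$ is a finite union of definable sets $Z_i$ with the following property. For each $i$ there are a subdatum $(Q,X_Q)$ with $Z_i\subset X_Q$ and a connected normal subgroup $N\subset Q$, with quotient map $\rho:X_Q\to X'$, such that:*

*(a) every fibre of $\rho$ that meets $Z_i$ is contained in $\mathrm{unif}^{-1}(Y)$;*

*(b) the uniformization $\mathrm{unif}':X'\to S'$ is definable on $\rho(Z_i)$.*

The fibres in (a) are weakly special. Condition (b) does not depend on the level of $S'$, because a continuous lift of a definable map through a finite morphism is definable. The set $Z$ need not be complex or even analytic. Gao's theorem is the case of algebraic $Z$ (see §4).

**Corollary.** *Suppose the structure contains $\mathbb R_{\mathrm{an,exp}}$. Fix a definable fundamental set $\mathcal F$ on which $\mathrm{unif}$ is definable [G1, §10.1].*

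*(i) Outside finitely many translates of $\mathcal F$, every point of $Z$ lies on a positive-dimensional weakly special subset of $\mathrm{unif}^{-1}(Y)$.*

*(ii) Let $S$ be pure with $\mathbb Q$-simple adjoint group. A definable subset of $X$ has Zariski dense image, unless it is covered by finitely many translates of $\mathcal F$ and finitely many proper subdata.*

The exception in (i) is necessary, since $\mathcal F\cap\mathrm{unif}^{-1}(Y)$ is always definable.

**Theorem B (definable Ax–Schanuel).** *Suppose that $P_0^{\mathrm{ad}}$ is $\mathbb Q$-simple and that $P^{\mathrm{der}}$ is perfect. Let $W\subset X\times S$ be a closed irreducible complex analytic set definable in $\mathbb R_{\mathrm{an,exp}}$. Let $U$ be an irreducible component of the intersection of $W$ with the graph of $\mathrm{unif}$. If*
$$\dim W<\dim U+\dim S,$$
*then the image of $U$ in $S$ lies in a proper weakly special subvariety.*

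The hypotheses hold for $\mathcal A_g$, Hilbert modular varieties, and the universal abelian variety and its fibre powers. The equations of $W$ may involve, for example, $\log\tau_{11}$, $\tau_{11}^{\sqrt2}$, or arbitrary functions holomorphic near the closure of the bounded symmetric domain. Theorem 5.3 is a stronger version on the period torsor.

Neither hypothesis can be dropped. Write the modular uniformization as $j:\mathbb D\to Y(1)$, where $\mathbb D$ is the unit disc. The surfaces
$$\{(t,t/2;\ s,j(t/2))\},\qquad \{(t,t;\ s,e^{2\pi it})\}\qquad(t\in\mathbb D,\ s\in Y(1))$$
are counterexamples for $Y(1)^2$ and $Y(1)\times\mathbb G_m$ respectively.

**Theorem C (Bloch–Ochiai).** *Let $S$ be arbitrary, let $f:\mathbb C\to X^\vee$ be holomorphic, and let $\Omega$ be a connected component of $f^{-1}(X)$. Then the Zariski closure of $\mathrm{unif}(f(\Omega))$ is weakly special.*

Giacomini [Gi2] assumes that the pure part of $f$ is nonconstant and stays in the Harish-Chandra chart. He explicitly leaves open the case of constant pure part.

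All three theorems rest on **Theorem D** of §2, an Ax–Schanuel inequality over an arbitrary differential field $K$ of coefficients. It applies to every admissible graded-polarizable integral variation of mixed Hodge structure. Its case $K=\mathbb C$ is the Ax–Schanuel theorem of [BT2].

The proof of Theorem D is a relative form of the argument of Ax [Ax] and [BCFN], and Lemma 2.1 refines the "sparseness" used in [BCFN, C2]. Its special case Proposition 3.2 is an analogue of the Kolchin–Ostrowski theorem. For simple pure Shimura varieties, that proposition is close to the minimality results of [FS, BCFN, PiS]. The proof of Theorem C follows Bloch's classical strategy. We use no point counting directly.

## 2. Ax–Schanuel with coefficients

In this section $S$ is any smooth irreducible complex variety. Let $G$ be a linear algebraic group with Lie algebra $\mathfrak g$. Let $\pi:E\to S$ be an algebraic principal $G$-bundle, with $G$ acting on the left, equipped with a flat algebraic connection. In a flat local trivialization the connection form is $\omega=dg\,g^{-1}$. It is algebraic, and for vector fields $D,D'$ it satisfies
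$$D\,\omega(D')-D'\,\omega(D)-\omega([D,D'])=[\omega(D),\omega(D')].\tag{1}$$

Let $V\subset S$ be an irreducible subvariety and let $p\in E$ lie over $V^{\mathrm{sm}}$. Parallel transport around loops in $V^{\mathrm{sm}}$ takes $p$ to points $gp$. Let $\mathrm{Mon}(V,p)$ be the identity component of the Zariski closure of the group of these $g$. We assume:

$(*)$ *No group $\mathrm{Mon}(V,p)$ has a nontrivial character.*

This holds for the period torsor of an admissible graded-polarizable integral variation. Indeed, by Deligne's theorem the connected monodromy group of the weight-graded variation is semisimple, and the kernel of the action on the graded variation is unipotent.

Fix a $G$-variety $\Xi$ and an equivariant morphism $z:E\to\Xi$. Put
$$e(V)=\max_p\ \dim\big(\mathrm{Mon}(V,p)\cdot z(p)\big).$$
This dimension depends only on $\pi(p)$ and is locally the rank of a holomorphic matrix. So the maximum is attained over a Euclidean dense subset of $V^{\mathrm{sm}}$. If $z=\mathrm{id}_E$, then $e(V)=\dim\mathrm{Mon}(V,p)$.

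Now let $\mathbb C\subset K\subset L$ be fields and let $s\in S(L)$. Let $\bar K\subset\bar L$ be algebraic closures. The *locus* of $s$ is the smallest closed subvariety of $S_{\bar K}$ through $s$. A *model* of the locus is an irreducible closed subvariety $\mathcal V\subset S\times T$, with $\mathbb C[T]\subset\bar K$ finitely generated, whose base change to $\bar K$ is the locus.

For general $\theta\in T(\mathbb C)$, meaning $\theta$ in a dense Zariski open set, $\mathcal V_\theta$ is irreducible of dimension $\operatorname{trdeg}_KK(s)$. Let $e(s/K)$ be the least integer that bounds $e(\mathcal V_\theta)$ for general $\theta$. It does not depend on the model, since any two models are dominated by a third.

**Theorem D.** *Let $\mathcal D\subset\mathrm{Der}_{\mathbb C}(K)$ be a $K$-subspace of finite dimension $m$ that is closed under brackets. Let $\Delta$ be a set of derivations of $L$ with common field of constants $\mathbb C$. Suppose that $\delta|_K$ lies in the $L$-span of $\mathcal D$ for every $\delta\in\Delta$.*

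*Let $p\in E(L)$ be horizontal, that is, $\omega(\delta p)=0$ for all $\delta\in\Delta$. Put $s=\pi(p)$ and $x=z(p)$. Let $r$ be the dimension of the $L$-span of the restrictions $\delta|_{K(s,x)}$. Then*
$$m+\operatorname{trdeg}_KK(s,x)\ \ge\ r+e(s/K).$$

Thus the coefficients cost only $m$, whatever the transcendence degree of $K$. The derivations in $\Delta$ need not preserve $K$. This is essential for Theorem B, where $K$ consists of functions on an ambient space and $\Delta$ differentiates along a transcendental subvariety.

**Lemma 2.1.** *Let $H\subset G(\mathbb C)$ be the connected Lie subgroup with complex Lie algebra $\mathfrak h$, and let $M$ be its Zariski closure. Let $N\subset M$ be a connected algebraic subgroup without nontrivial characters. Then $\dim(N\cdot y)\le\dim(\mathfrak h\cdot y)$ for every $y\in\Xi(\mathbb C)$.*

*Proof.* By Chevalley's theorem, $\mathfrak m':=[\mathfrak m,\mathfrak m]=[\mathfrak h,\mathfrak h]\subset\mathfrak h$. The group $M/[M,M]$ is the product of a torus and a vector group. Write $\mathfrak t\oplus\mathfrak a$ for its Lie algebra.

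The projection $\mathfrak h\to\mathfrak a$ is onto, because $H$ is Zariski dense and linear subspaces of a vector group are algebraic. The projection $\operatorname{Lie}N\to\mathfrak t$ is zero.

The stabilizer of $y$ has algebraic image in $M/[M,M]$, so the Lie algebra of this image has the form $\mathfrak t'\oplus\mathfrak a'$. Hence $\mathfrak my/\mathfrak m'y=\mathfrak t/\mathfrak t'\oplus\mathfrak a/\mathfrak a'$, and
$$\dim Ny\le\dim\mathfrak m'y+\dim\mathfrak a/\mathfrak a'\le\dim\mathfrak hy.\qquad\square$$

*Proof of Theorem D.* Derivations extend uniquely to algebraic closures, and the field of constants remains $\mathbb C$. So we may assume that $K$ and $L$ are algebraically closed.

For an intermediate field $F$ finitely generated over $K$, put
$$\mathcal T(F)=\{D\in\mathrm{Der}_{\mathbb C}(F): D|_K\in F\mathcal D\}.$$
It is an extension of $F\otimes_K\mathcal D$ by $\mathrm{Der}_K(F)$, so it has dimension $m+\operatorname{trdeg}_KF$. The space $L\otimes_F\mathcal T(F)$ consists of the derivations $F\to L$ whose restriction to $K$ lies in $L\mathcal D$.

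Moreover $\mathcal T(F)$ is closed under brackets. Indeed, let $(\partial_i)$ be a basis of $\mathcal D$, and write $D|_K=\sum a_i\partial_i$ and $D'|_K=\sum b_i\partial_i$. Then
$$[D,D']|_K=\sum_i(Db_i-D'a_i)\partial_i+\sum_{i,j}a_ib_j[\partial_i,\partial_j].$$

*Step 1: a constant Lie algebra.* Take $F=K(p)$. Consider the linear map $\mathcal T(F)\to\mathfrak g\otimes F$ given by $D\mapsto\omega(Dp)$. Let $\mathcal K$ be its kernel and $I$ its image.

Each $\delta|_F$ lies in $L\otimes\mathcal K$, so the common constants of $\mathcal K$ in $F$ are $\mathbb C$. By (1), $I$ is stable under the coordinatewise action of $\mathcal K$. The vectors of the reduced echelon basis of $I$ are therefore killed by $\mathcal K$. Hence $I=\mathfrak h\otimes F$ for a complex subspace $\mathfrak h\subset\mathfrak g$. Applying (1) to $D,D'$ with images in $\mathfrak h$ shows that $\mathfrak h$ is a Lie subalgebra.

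*Step 2: the dimension count.* Put $F_0=K(s,x)$, and let $h$ be the dimension of $(\mathfrak h\otimes L)\cdot x\subset T_x\Xi$. The map
$$L\otimes\mathcal T(F)\to T_x\Xi,\qquad D\mapsto\omega(Dp)\cdot x$$
has rank $h$. If $D$ kills $F_0$, then $Dp$ is vertical, and equivariance gives $\omega(Dp)\cdot x=Dx=0$. So the map factors through the surjective restriction map onto $L\otimes\mathcal T(F_0)$. The induced map kills every $\delta|_{F_0}$. Therefore
$$m+\operatorname{trdeg}_KF_0\ge r+h.$$

*Step 3: $h\ge e(s/K)$.* The locus of $p$ in $E_K$ has function field $F$. Since $\mathrm{Der}_K(F)\subset\mathcal T(F)$, the form $\omega$ takes values in $\mathfrak h$ on its smooth part. Also, $\dim\mathfrak h\,z(p')\le h$ is a closed condition on $p'\in E$, defined over $\mathbb C$ and satisfied by $p$.

Take models of the loci of $p$ and $s$ over the same $T$. For general $\theta$ we obtain a smooth irreducible locally closed subvariety $V'\subset E$ with three properties:

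- it maps dominantly to $\mathcal V_\theta^{\mathrm{sm}}$;
- $\omega(TV')\subset\mathfrak h$;
- $\dim\mathfrak h\,z(p')\le h$ for all $p'\in V'$.

Let $c$ be a smooth loop in $V'$ based at $p'$. Write $c(t)=g(t)\tilde c(t)$ with $\tilde c$ horizontal and $g(0)=1$. Then $\dot gg^{-1}=\omega(\dot c)\in\mathfrak h$, so the holonomy of $\pi\circ c$ lies in the group $H$ of Lemma 2.1.

The image of $\pi_1(V')$ has finite index in $\pi_1(\mathcal V_\theta^{\mathrm{sm}})$, as for any dominant morphism of smooth irreducible varieties [Kl, 2.10]. So $\mathrm{Mon}(\mathcal V_\theta,p')$ lies in the Zariski closure of $H$. Choose $p'$ at which $e(\mathcal V_\theta)$ is attained. Then $(*)$ and Lemma 2.1 give $e(\mathcal V_\theta)\le h$. $\square$

## 3. Mixed Shimura varieties

Return to $S=\Gamma\backslash X$. Let $\mathrm{unif}_0:X_0\to S_0$ be the uniformization of the pure part, with $X_0\subset\mathbb C^n$ in its bounded realization. The space $X$ is the preimage of $X_0$ under the algebraic map $X^\vee\to X_0^\vee$ [G1, §4].

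Theorems A–C do not depend on the level. We may thus assume that $S$ and $S_0$ have neat level and that $\Gamma$ is a Zariski dense subgroup of $G:=P^{\mathrm{der}}_{\mathbb C}$ [G1, Remark 2.2]. The group $G$ acts transitively on $X^\vee$.

A faithful representation of $P$ gives an admissible variation on $S$ (Wildeshaus; see [G1, Theorem 3.7]). Its period torsor $E$ is an algebraic flat $G$-bundle [BT2, §2]. Analytically,
$$E=\Gamma\backslash(X\times G),\qquad\gamma(x,g)=(\gamma x,g\gamma^{-1}).$$
The equivariant map $z:E\to X^\vee$, $[x,g]\mapsto gx$, is algebraic because the Hodge filtration is algebraic. Its differential is an isomorphism on each horizontal space. The map $\ell(x)=[x,1]$ is horizontal, and $\pi\ell=\mathrm{unif}$ and $z\ell=\mathrm{id}$.

We use two facts.

**(F1)** [G1, Theorems 3.6 and 8.1; the normality is due to André.] The smallest weakly special subvariety $V^{\mathrm{ws}}$ containing an irreducible subvariety $V$ has dimension $e(V)$. If $V$ lies in no proper special subvariety, its connected monodromy group $N$ is a normal $\mathbb Q$-subgroup of $P$. In that case $V^{\mathrm{ws}}=\mathrm{unif}(\rho^{-1}\rho(x))$ for every $x\in\mathrm{unif}^{-1}(V)$, where $\rho:X\to X'$ is the quotient by $N$.

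**(F2)** For a subdatum $X_1\subset X$, the variety $X_1^\vee$ is closed in $X^\vee$, and $X_1$ is a connected component of $X_1^\vee\cap X$. For pure data this is the standard property of the Borel embedding. The mixed case follows because the fibres of $X_1^\vee$ over its pure part are orbits of a unipotent group in affine spaces, and so are closed.

Call $s\in S(L)$ *Hodge generic* if it lies on no proper special subvariety. Write $[\rho]:S\to S'$ for the morphism induced by $\rho$.

**Lemma 3.1.** *Let $s\in S(L)$ be Hodge generic, and let $\mathcal V$ be a model of its locus over $\bar K$. There is a connected normal subgroup $N$ of $P$, contained in $P^{\mathrm{der}}$, that is the connected monodromy group of $\mathcal V_\theta$ for general $\theta$. For these $\theta$, the variety $\mathcal V_\theta^{\mathrm{ws}}$ is the image of a fibre of the quotient $\rho$ by $N$. In particular $[\rho](s)\in S'(\bar K)$.*

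*Proof.* After shrinking $T$, the smooth locus of $\mathcal V\to T$ is a topological fibre bundle over $T$ [V, Corollaire 5.1]. So the monodromy groups of the fibres are conjugate under $\Gamma$.

There are only countably many proper special subvarieties, and none contains the image of $\mathcal V$. Hence some fibre lies in none of them. By (F1) its monodromy group $N$ is normal, so all fibres have monodromy group $N$. By [G1, Theorem 8.1], each $\mathcal V_\theta^{\mathrm{ws}}$ is then the image of a fibre of $\rho$. Thus $[\rho]$ is constant on the general $\mathcal V_\theta$, and hence on the locus of $s$. $\square$

**Proposition 3.2 (Ax–Lindemann over a differential field).** *Let $K$ carry $m$ commuting, linearly independent derivations. Suppose they extend to derivations of $L$ with common constants $\mathbb C$. Let $p\in E(L)$ be horizontal, with $z(p)\in X^\vee(K)$ and $s=\pi(p)$ Hodge generic. Then, in Lemma 3.1, the general $\mathcal V_\theta$ is itself the image of a fibre of $\rho$.*

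*Proof.* Theorem D applies with $r=m$. It gives $\dim\mathcal V_\theta\ge e(\mathcal V_\theta)=\dim\mathcal V_\theta^{\mathrm{ws}}$ for general $\theta$. $\square$

We shall also use the *Wronskian criterion* [Ko, Chapter II, §1]. In a field with commuting derivations, elements $f_1,\dots,f_k$ are linearly independent over the constants if and only if $\det(\partial^{\alpha_i}f_j)\ne0$ for some multi-indices $\alpha_1,\dots,\alpha_k$.

## 4. Proof of Theorem A

Let $\mathfrak u$ be an ultrafilter on the Boolean algebra of definable subsets of $Z$. The space of such ultrafilters is compact. So it suffices to find one member of $\mathfrak u$ satisfying (a) and (b).

Choose a subdatum $X_Q$ of least dimension with $Z\cap X_Q\in\mathfrak u$. Replace $X$ by $X_Q$, and replace $Y$ by its preimage in the corresponding Shimura variety.

Let $m$ be the least dimension of a member of $\mathfrak u$. If $m=0$, take a point and $N=1$. Otherwise some member is parametrized by an injective definable $C^1$ map $x:C\to X$, where $C\subset\mathbb R^m$ is an open cell. Transfer $\mathfrak u$ to $C$. Every member of $\mathfrak u$ then contains an open cell belonging to $\mathfrak u$. On such a cell, any given finite set of definable functions can be assumed to be $C^k$, for any fixed $k$.

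We say that a property holds *for most $t$* if it holds on a member of $\mathfrak u$. The property itself need not be definable.

Let $K$ be the field of definable functions $C\to\mathbb C$, modulo equality for most $t$. It is algebraically closed. The $\partial_i=\partial/\partial t_i$ are commuting, independent derivations of $K$ with constants $\mathbb C$. We have $x\in X^\vee(K)$. A variety $A$ over $K$ specializes to complex varieties $A_t$, and any finite list of polynomial identities over $K$ remains true for most $t$. Put $p(t)=\ell(x(t))$.

**Step 1. No proper special subvariety contains $\mathrm{unif}(x(t))$ for most $t$.**

Suppose that $\mathrm{unif}(X_1)$ does, and shrink $C$ accordingly. In an equivariant projective embedding of $X^\vee$, all the $\gamma X_1^\vee$ with $\gamma\in\Gamma$ are cut out by equations of one degree $d$. We may assume that $x(C)$ lies in one affine chart.

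Choose a $\mathbb C$-basis for the span in $K$ of the monomials in $x$ of degree at most $d$. Shrink $C$ so that the expansions of the monomials in this basis hold on $C$, and so that some Wronskian of the basis vanishes nowhere on $C$. Then a polynomial in $x$ of degree at most $d$ that vanishes on a nonempty open subset of $C$ vanishes on all of $C$.

By Baire's theorem, some $x^{-1}(\gamma X_1)$ has interior. Hence $x(C)\subset\gamma X_1^\vee$. By (F2) and connectedness, $x(C)\subset\gamma X_1$. This contradicts the choice of $X_Q$.

**Step 2. A differential equation for $p(t)$.**

Let $(b_k)$ be a basis of $\mathfrak g$. Let $\eta_k$ be the horizontal algebraic vector field on $E$ with $dz(\eta_k)=b_k\cdot z$. Choose $a_{ik}\in K$ with $\partial_ix=\sum_k a_{ik}\,b_k\cdot x$. For most $t$,
$$\partial_ip=\sum_ka_{ik}(t)\,\eta_k(p),\tag{2}$$
since both sides are horizontal and have the same image under $dz$. Put $D_i=\partial_i+\sum_k a_{ik}\eta_k$. This is a derivation of the structure sheaf of $E_K$, and it computes $\partial/\partial t_i$ along solutions of (2).

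*Claim.* Let $A\subset E_K$ be a closed subvariety whose ideal is stable under all $D_i$. There is a cell in $\mathfrak u$ on which every solution $q$ of (2) that satisfies $q(t)\in A_t$ for one $t$ does so for all $t$.

To see this, cover $E$ by finitely many affine open sets. On each, choose generators $f_l$ of the ideal and identities $D_if_l=\sum_{l'}c_{ill'}f_{l'}$. Choose a cell on which all coefficients are $C^1$, these identities hold, and the zero sets agree on overlaps. The set of $t$ with $q(t)\in A_t$ is closed. It is also open, by uniqueness for the linear differential equations satisfied by the functions $f_l(t,q(t))$ along segments. Cells are connected, so the claim follows.

The same proof works on $E\times\mathbb A^1$, with the $\eta_k$ acting trivially on the second factor.

**Step 3. A differential field with no new constants.**

By noetherianity there is a smallest closed subset $A\subset E_K$ such that $p(t)\in A_t$ for most $t$.

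Let $O\subset E$ be affine open, and let $f$ be a regular function on $O_K$ vanishing on $A$. Differentiating shows that, for most $t$, either $p(t)\notin O$ or $(D_if)(t,p(t))=0$. By minimality, $D_if$ vanishes on $A\cap O_K$. So the ideal of $A$ is stable under the $D_i$.

In characteristic zero, the minimal primes over a stable ideal are stable. The claim therefore applies to the irreducible components of $A$, on a common cell. One component contains $p(t)$ for one $t$ in that cell, and hence for all. So $A$ is irreducible, and the $D_i$ act on $L=K(A)$.

Let $\varphi=f/g\in L$ be killed by all $D_i$, with $f,g$ regular on some $O_K$. The closure of the graph of $\varphi$ in $(E\times\mathbb A^1)_K$ has a stable ideal. Take a sufficiently small cell as in the claim for this subvariety. By minimality of $A$, the cell contains a point $t_0$ with $p(t_0)\in O$ and $g(t_0,p(t_0))\ne0$.

Put $c=\varphi(t_0,p(t_0))$, and apply the claim to the solution $(p(t),c)$. For most $t$, either $p(t)\notin O$ or $(f-cg)(t,p(t))=0$. By minimality, $\varphi=c$. So $L$ has constants $\mathbb C$.

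**Step 4. Conclusion.**

The generic point $\mathbf p\in E(L)$ of $A$ is horizontal for the $D_i$. By minimality of $A$, we have $z(\mathbf p)=x$ and $s:=\pi(\mathbf p)\in Y(L)$. By Step 1, $s$ is Hodge generic. So Proposition 3.2 applies.

Let $V\subset Y_K$ be the locus of $s$. The inclusion $\mathbb C[T]\subset K$ is represented by a definable map $\theta(t)$, which lies in any given dense Zariski open subset of $T$ for most $t$. So, for most $t$, the variety $V_t=\mathcal V_{\theta(t)}$ is the image of a fibre of $\rho$, lies in $Y$, and contains $\mathrm{unif}(x(t))$. Since $\Gamma$ permutes the fibres of $\rho$, this proves (a).

Finally, $[\rho](s)\in S'(K)$ is represented by a definable map. This map equals $\mathrm{unif}'(\rho(x(t)))$ for most $t$, which proves (b). $\square$

*Proof of the Corollary.* We may take $\Gamma$ neat. If the fibres of $\rho$ are points, then (b) says that $\mathrm{unif}$ is definable on $Z_i$. Choose a definable section $\sigma:S\to\mathcal F$, and divide $Z_i$ into cells on which $\sigma\circ\mathrm{unif}$ is continuous. On each cell, this map and the inclusion lift the same map to $S$, so they differ by a single element of $\Gamma$. This proves (i). In (ii), simplicity forces a positive-dimensional fibre of a quotient of $X$ to be all of $X$. $\square$

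*Recovering Gao's theorem.* Let $Z$ be a maximal irreducible algebraic subset of $\mathrm{unif}^{-1}(Y)$, and use the semialgebraic structure. Some $Z_i$ contains an open piece of $Z$ whose image under $\rho$ is a connected complex manifold $U'$, of dimension $r$ say. By (b), the graph of $\mathrm{unif}'$ over $U'$ is semialgebraic and complex analytic, so its Zariski closure has dimension $r$. Theorem D with $K=\mathbb C$, together with (F1), forces $r=0$. Thus $Z$ lies in a fibre of $\rho$. It equals that fibre by (a) and maximality.

## 5. Proof of Theorem B

In this section "definable" refers to $\mathbb R_{\mathrm{an,exp}}$. Definable sets have analytic cell decompositions [DM1] and $C^1$ Whitney stratifications compatible with given definable subsets [DM2]. We use the following results of Peterzil–Starchenko ([PS1]; see also [MPT, §2]).

- A definable analytic set has a definable singular locus and finitely many irreducible components, all definable.
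- (Chow) A closed definable analytic subset of a quasi-projective variety is algebraic.
- (Remmert–Stein) Let $A$ be a closed definable analytic subset of a definable complex manifold $M$. Every closed definable analytic subset of $M\setminus A$ has analytic closure in $M$.

We also use two classical theorems on boundary values. A *triangle at $\zeta\in\partial\mathbb D$* is an open, truncated, symmetric Stolz angle of opening $\pi/2$ with vertex $\zeta$.

- (Plessner [CL, Chapter 8]) Let $g$ be meromorphic on $\mathbb D$. At almost every $\zeta$, either $g$ has a finite angular limit, or $g$ maps every triangle at $\zeta$ onto a dense subset of $\mathbb P^1$. In the second case $\zeta$ is called a *Plessner point*.
- (Luzin–Privalov, local form) Let $h$ be meromorphic on an open subset of $\mathbb D$. Suppose that, at each point of a measurable set $A\subset\partial\mathbb D$, this open set contains a triangle in which $h$ tends to $0$ at the vertex. Then $h$ vanishes identically on these triangles at almost every point of $A$.

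The local form is given by Privalov's construction [Ks, III.D]. Any subset of $A$ of positive measure contains a compact set of positive measure over which the convergence is uniform and small triangles form a Jordan domain with rectifiable boundary. The F. and M. Riesz theorem then applies to that domain.

### Boundary behaviour of definable sets

Call a subset of $\mathbb C^n$ *$d$-thin* if it lies in a countable union of locally closed complex submanifolds of dimension at most $d$. By the rank theorem and induction on the dimension of the source, the image of a holomorphic map of rank at most $d$ is $d$-thin.

**Lemma 5.1.** *The closure of a definable $d$-thin set $A$ is $d$-thin.*

*Proof.* Take a Whitney stratification of $\bar A$ compatible with $A$. Consider the condition that a real tangent space lies in a complex subspace of dimension at most $d$. This condition is closed.

By Baire's theorem it holds on a dense subset of each stratum contained in $A$, and hence on all of that stratum. By Whitney's condition (a) it holds on every stratum of $\bar A$.

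Now divide the strata into analytic cells. The complexification of a local analytic parametrization of a cell has rank at most $d$ at real points, and hence everywhere. So each cell is $d$-thin. $\square$

**Proposition 5.2.** *Let $\bar S_0\subset\mathbb P^\nu$ be a projective closure of $S_0$. Let $W_0\subset X_0\times\bar S_0$ be closed, analytic and definable. Suppose $W_0$ contains the graph of $\mathrm{unif}_0$ over a closed irreducible analytic curve $C\subset X_0$. Then no point of this graph is isolated in its fibre of $W_0\to X_0$.*

The curve $C$ is not assumed to be definable.

*Proof.* The normalization of $C$ carries nonconstant bounded holomorphic functions, so it is covered by the disc. Let $f:\mathbb D\to C$ be the resulting map. By Fatou's theorem, $f$ has an angular limit $f^*(\zeta)$ for almost every $\zeta$. This limit lies in $\partial X_0$. Otherwise the image of the radius would converge in $C$, hence in its normalization, and the radius itself would converge inside $\mathbb D$.

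Put $\sigma=\mathrm{unif}_0\circ f$. Choose an affine chart $\mathbb A^\nu$ meeting $\sigma(\mathbb D)$.

*Step 1: for some coordinate $y$ on $\mathbb A^\nu$, the set $A$ of Plessner points of $y\circ\sigma$ has positive measure.*

Otherwise $\sigma$ has angular limits in $\mathbb A^\nu$ almost everywhere. Since $\mathrm{unif}_0$ is a covering and $f^*\in\partial X_0$, almost all these limits lie in $\bar S_0\setminus S_0$. Choose a polynomial $h$ that vanishes on $(\bar S_0\setminus S_0)\cap\mathbb A^\nu$ but not identically on $\sigma(\mathbb D)$. Then $h\circ\sigma$ contradicts the Luzin–Privalov theorem.

Fix such a coordinate $y$, and discard from $A$ the points where $f^*$ does not exist.

*Step 2: descent.*

Suppose the proposition fails. Let $W^\circ$ be the set of points of $W_0\cap(X_0\times\mathbb A^\nu)$ that are isolated in their fibre. It is definable, and its complement in $W_0$ is closed analytic. So $(f,\sigma)(t)\in W^\circ$ for all but countably many $t$.

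Call a definable locally closed complex submanifold $B\subset\mathbb C^n$ *good* if, for a set of $\zeta\in A$ of positive outer measure, $f$ maps some triangle at $\zeta$ into $B$. The domain $X_0$ is good. Choose a good $B$ of least dimension $d$. Since $f$ is nonconstant, $d\ge1$.

The analytic space $W_B=W^\circ\cap(B\times\mathbb A^\nu)$ has discrete fibres over $B$, so it has dimension at most $d$. For $a\in\mathbb C$, let $B_a\subset B$ be the projection of $W_B\cap\{y=a\}$. These sets form a definable family. For all but countably many $a$, the function $y-a$ vanishes identically on no component of $W_B$, and then $B_a$ is $(d-1)$-thin. Fix a countable dense set $\Lambda\subset\mathbb C$ of such values $a$.

Let $\zeta$ be one of the points witnessing that $B$ is good. Take a sequence of triangles shrinking to $\zeta$. Their images under $y\circ\sigma$ are open and dense. By Baire's theorem, a dense set of values $a$ is attained in every one of these triangles, at points $t$ with $(f,\sigma)(t)\in W_B$. Hence
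$$\{a\in\mathbb C: f^*(\zeta)\in\overline{B_a}\}$$
is dense. This set is also definable, so it has interior and meets $\Lambda$.

Since $\Lambda$ is countable, there is one $a\in\Lambda$ such that $f^*(\zeta)\in\overline{B_a}$ on a subset of $A$ of positive measure. By Lemma 5.1, there is a complex submanifold $B'$ of dimension less than $d$ such that $f^*(\zeta)\in B'$ on a subset $A'\subset A$ of positive measure. We may take $B'$ to be the zero set in a ball $O$ of finitely many functions $h_j$ holomorphic near $\bar O$. Then $B'$ is definable.

The functions $h_j\circ f$ are holomorphic on $f^{-1}(O)$ and have angular limit $0$ on $A'$. By the local Luzin–Privalov theorem, $B'$ is good. This contradicts the choice of $d$. $\square$

### The theorem on the period torsor

Let $\tau:E\to X_0^\vee$ be $z$ followed by the projection to the pure part. Put $E^+=\tau^{-1}(X_0)=z^{-1}(X)$.

**Theorem 5.3.** *Assume the hypotheses of Theorem B on $P$. Let $U\subset X$ be a closed irreducible analytic set whose image lies in no proper weakly special subvariety. If $W\subset E^+$ is a closed definable analytic set containing $\ell(U)$, then*
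$$\dim W\ge\dim U+\dim G.$$

This implies Theorem B. Indeed, $(z,\pi):E^+\to X\times S$ is a submersion with fibres of dimension $\dim G-\dim S$, and we apply Theorem 5.3 to the preimage of the given set.

*Proof.* Take $W$ irreducible and of least dimension. Then:

$(\dagger)$ *No proper closed definable analytic subset of $W$ contains $\ell(U)$.*

*Step 1: the coefficient field.* Let $\mathcal M$ be the field of definable meromorphic functions on $W$. For nonzero $\varphi\in\mathcal M$, the zeros and poles of $\varphi$, together with $W^{\mathrm{sing}}$, form a set as in $(\dagger)$. Choose a coordinate polydisc in $U^{\mathrm{sm}}$ that $\ell$ maps into $W^{\mathrm{sm}}$. Restriction embeds $\mathcal M$ in the field $L$ of meromorphic functions on this polydisc. Let $\Delta$ be the set of coordinate derivations of $L$. The map $\ell$ defines a horizontal point $p\in E(L)$, with coordinates in $\mathcal M$.

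Let $m$ be the generic rank of $\tau$ on $W$, and put $k=\dim W-m$. Choose coordinates $\tau_1,\dots,\tau_m$ of $\tau$ and rational functions $y_1,\dots,y_k$ on $E$ that together are local coordinates at a general point of $W$. The corresponding partial derivatives preserve $\mathcal M$. Put
$$K=\{\varphi\in\mathcal M:\partial\varphi/\partial y_j=0\text{ for all }j\},\qquad\mathcal D=\bigoplus_iK\,\partial/\partial\tau_i.$$
For $\varphi\in K$ and $\delta\in\Delta$, the chain rule gives $\delta\varphi=\sum_i(\delta\tau_i)\,\partial\varphi/\partial\tau_i$. So the hypotheses of Theorem D hold.

*Step 2: $\operatorname{trdeg}_KK(p)\le k$.* The fibres of $\tau|_W$ are closed definable analytic subsets of the algebraic fibres of $\tau$. They are therefore algebraic.

Take any $k+1$ rational functions on $E$ that are defined generically on $W$. Near a general point $w\in W$, the fibre is a $k$-dimensional manifold with coordinates $y_j$. The $k+1$ functions satisfy a nontrivial polynomial relation on it, of some degree $d$ depending on $w$. So all Wronskians in the $\partial/\partial y_j$ of their monomials of degree at most $d$ vanish at $w$.

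By Baire's theorem, for some $d$ these Wronskians vanish identically. By the Wronskian criterion, the monomials are linearly dependent over $K$. This proves the bound.

Now $s=\pi(p)$ is Hodge generic. Let $N$ be the group given by Lemma 3.1. Theorem D, applied with the equivariant map $\mathrm{id}_E$, gives
$$\dim W=m+k\ge\dim U+\dim N.$$

*Step 3: $N=P^{\mathrm{der}}$.* The image of $N$ in $P_0^{\mathrm{ad}}$ is either trivial or the whole group. In the second case $P^{\mathrm{der}}/N$ is both unipotent and perfect. It is then trivial, and we are done.

Suppose the image is trivial. By Lemma 3.1, the image of $s$ in $S_0$ is algebraic over $K$. It is thus defined over $K$, because $K$ is algebraically closed in $\mathcal M$. Hence the map $W\to X_0\times S_0$ given by $\tau$ and $E\to S\to S_0$ has generic rank $m$.

Choose a projective compactification $\bar E$ of $E$ to which the maps to $X_0^\vee$ and $\bar S_0$ extend. By definable Remmert–Stein, the closure of $W$ in the part of $\bar E$ over $X_0$ is analytic. Its image $W_0\subset X_0\times\bar S_0$ is closed analytic by the proper mapping theorem. The set $W_0$ is definable and irreducible of dimension $m$, and its projection to $X_0$ has generic rank $m$.

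The points of $W_0$ that are not isolated in their fibre therefore form a proper closed definable analytic subset. By $(\dagger)$, there is a point $x_0$ in the image of $U$ in $X_0$ such that $(x_0,\mathrm{unif}_0(x_0))$ is isolated in its fibre.

The closed analytic set
$$\{x\in X_0:(x,\mathrm{unif}_0(x))\in W_0\}$$
contains the image of $U$. That image is connected. It is not a point, since the fibres of $X\to X_0$ are proper weakly special subsets. So this analytic set has positive dimension at $x_0$. Cutting by affine hyperplanes, we find in it a closed irreducible curve through $x_0$. This contradicts Proposition 5.2. $\square$

## 6. Proof of Theorem C

We argue by induction on $\dim S$, and may assume that $f$ is nonconstant. Replace $X$ by the smallest subdatum containing $f(\Omega)$. By (F2), $f$ still maps into $X^\vee$. By Baire's theorem and analytic continuation, $s=\mathrm{unif}\circ f$ is a Hodge generic point over the field $L$ of meromorphic functions on $\Omega$.

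Let $Y$ be the Zariski closure of $s(\Omega)$. Let $K$ be the field generated over $\mathbb C$ by the coordinates of $f$ and all their derivatives. Apply Proposition 3.2 to $p=\ell\circ f$.

Suppose first that $\dim\mathcal V_\theta>0$. Then $\dim S'<\dim S$. The map $\rho$ extends algebraically to $X^\vee$ [G1, Lemma 6.3], so by induction the Zariski closure $Y'$ of $[\rho](Y)$ is weakly special. The $\mathcal V_\theta$ sweep out a dense subset of $Y$, so $Y$ is an irreducible component of $[\rho]^{-1}(Y')$. The components of $\mathrm{unif}^{-1}(Y)$ are therefore algebraic, and $Y$ is weakly special by [G1, Corollary 8.3].

It remains to exclude the case that $s$ is algebraic over $K$.

*Case 1: the pure part $f_0$ of $f$ is nonconstant.* By Liouville's theorem, $\mathbb C\setminus\Omega$ is not discrete. So the semianalytic set $\partial\Omega$ contains an arc. The map $\mathrm{unif}_0\circ f_0$ is algebraic over the meromorphic functions on $\mathbb C$. Hence it extends holomorphically from one side across a subarc, as a map to $\bar S_0$.

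On this subarc $f_0$ takes values in $\partial X_0$, so the extension takes values in $\bar S_0\setminus S_0$. By the identity theorem it does so everywhere, which is absurd.

*Case 2: $f_0$ is constant.* Then $\Omega=\mathbb C$, and $s$ maps into a fibre of $S\to S_0$. This fibre is a torus torsor over an abelian variety. We use its description in [G1, §§2.2, 4, 7].

Let $\mathsf U$ and $\mathsf V$ be the parts of weight $-2$ and $-1$ of the unipotent radical $R_u(P)$, and let $\Psi$ be the commutator pairing. The universal cover of the fibre is $\mathsf U(\mathbb C)\times\mathsf V(\mathbb R)$, with coordinates $(u,v)$. Write $v=v^-+v^0$ for the Hodge decomposition, with $v^0\in F^0\mathsf V$. As an algebraic variety, the cover is the affine space $R_u(P)(\mathbb C)/F^0$, with coordinates
$$v^-\qquad\text{and}\qquad w=u-\tfrac12\Psi(v^-,v^0).$$
Real translations preserve $\operatorname{Im}u$. In a basis of the lattice in $\mathsf U$, the functions $\exp(-2\pi\operatorname{Im}u_j)$ are Hermitian norms on the associated $\mathbb G_m$-torsors.

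Evaluate these coordinates along $f$, and put
$$\Phi(r)=\int_0^{2\pi}\big(|\operatorname{Im}w|+|v^-|^2\big)(re^{i\vartheta})\,d\vartheta.$$
Since $f$ is nonconstant, its Fourier coefficients give $\Phi(r)\ge cr$ for some $c>0$ and all large $r$. Write $T(r,\cdot)$ for the Nevanlinna characteristic. We have three estimates.

1. $\Phi(r)=O(T(r,s)+1)$. Jensen's formula on the abelian variety bounds the mean of $|v^-|^2$. The First Main Theorem, applied to the zero and infinity sections of the compactified torsors, bounds the mean of $|\operatorname{Im}u|$. Finally $|w-u|=O(|v^-|^2)$.

2. $T(r,f)=O(\log\Phi(r))$. This follows from concavity of the logarithm and Kolmogorov's inequality $\|w\|_{1/2}\ll\|\operatorname{Im}w\|_1+|w(0)|$ on circles [Ks, Chapter V].

3. $T(r,s)=O(T(r,f)+\log r)$ outside a set of finite measure. This follows from the lemma on the logarithmic derivative [H], since $s$ is algebraic over the field generated by finitely many derivatives of $f$.

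Together they give $\Phi(r)=O(\log\Phi(r)+\log r)$ for arbitrarily large $r$. This contradicts $\Phi(r)\ge cr$. $\square$
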